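\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Dfi}{Definition}
\newtheorem{Rm}{Remark}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bP}{\vec{\Phi}}
\newcommand{\bH}{\vec{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Immersed Surfaces of Finite Total Mean Curvature into Manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that every possibly branched immersion of a closed oriented surface into $\R^n$ has a reparametrization with Lipschitz constant at most $C\int|\bH|$, where $C$ depends only on the reference surface. We deduce that the compactness theorem of Mondino and Rivi\`ere extends to sequences with bounded area and mean curvature bounded only in $L^1$. In every genus, a subsequence converges uniformly, after reparametrization and with a uniform Lipschitz bound, and no area is lost. For spheres the homotopy class is preserved and the limit splits into countably many conformal bubbles. Compactness fails for every exponent $p<1$, and the absence of necks holds exactly for $p>1$.}

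\medskip
\noindent{\bf Math. Class.} 53A05, 53C42, 49Q15, 30C70, 53C23.

\section{Introduction}

In this paper $M$ is a closed Riemannian manifold, isometrically embedded in $\R^n$, and $\Sigma$ is a closed connected oriented surface. We fix a metric $g_0$ on $\Sigma$, the round one if $\Sigma=\Sp^2$, and use it to measure Lipschitz constants. The M\"obius group is denoted by ${\mathcal M}^+(\Sp^2)$.

A sequence of spheres of bounded area in a class of $\pi_2(M)$ may split into pieces joined by long thin necks, and the class may then be lost in the limit. This is the difficulty met by Sacks and Uhlenbeck \cite{SaU}. Mondino and Rivi\`ere showed that an $L^2$ bound on the second fundamental form $\mathbb I$ removes it.

\begin{Th}\label{th-MR}\cite{MR}
Let $\bP_k:\Sp^2\to M$ be weak, possibly branched, conformal immersions with $\int(1+|\mathbb I_k|^2)\,dvol_{g_k}$ bounded and diameters bounded away from zero. Along a subsequence there are bilipschitz homeomorphisms $\Psi_k$ such that $\bP_k\circ\Psi_k$ converges uniformly to a Lipschitz map $f_\infty$, and the areas converge. Finitely many M\"obius reparametrizations of $\bP_k$ converge, weakly in $W^{2,2}_{loc}$ outside finite sets, to branched immersions $\xi^i$. The image of $f_\infty$ is the union of their images, and its area and current are the sums of theirs. \hfill$\Box$
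\end{Th}

Chen and Li \cite{CL} proved a bubble tree theorem in every genus, with degenerating conformal classes allowed, under bounds on the area and on $\int|\bH|^2$. See \cite{We} for the behaviour of the Gauss curvature and \cite{GWZ} for surfaces with free boundary. These works all rely on the exponent $2$, for which the energy is scale invariant and each bubble costs a fixed amount. Under a bound on $\int|\bH|$ alone, Allard's theorem \cite{Al} gives a limit varifold, but neither a parametrization nor a homotopy class.

Our aim is to treat the whole range of exponents $p\ge1$. We use the following class of maps.

\begin{Dfi}
A nonconstant Lipschitz map $\bP:\Sigma\to\R^n$ belongs to ${\mathcal F}^1_\Sigma$ if there are a smooth metric $g_*$ on $\Sigma$ and a continuous function $w\ge0$ such that the induced metric is $g=w^2g_*$ almost everywhere, and $\Delta_{g_*}\bP=2w^2\bH$ with $\bH\in L^1(dvol_g)$. \hfill$\Box$
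\end{Dfi}

This class contains all smooth immersions. It also contains the branched conformal immersions of \cite{MR} and \cite{CL}, since these lie in $W^{2,2}$ and have a conformal factor that is continuous, also at the branch points \cite[Theorem 3.1]{KL}. For maps into $M$, the mean curvature vectors in $M$ and in $\R^n$ differ by a bounded vector, so either may be used in Theorem \ref{th-main}.

For $u\in W^{1,2}(\Sigma,\R^n)$ put $Ju=\p_1u\wedge\p_2u$, computed in a positive orthonormal frame. The {\it oriented varifold} $V(u)$ is the image of the measure $|Ju|\,dvol_{g_0}$ under $(u,Ju/|Ju|)$, and $\|V(u)\|$ is its projection to $\R^n$. It has mass $\Area(u)$ and determines the current $u_*[\Sigma]$. Our main result is the following.

\begin{Th}\label{th-main}
Let $\bP_k\in{\mathcal F}^1_\Sigma$ take values in $M$ and satisfy
\[
{\mathcal L}:=\sup_k\int_\Sigma\big[1+|\bH_k|\big]\,dvol_{g_k}<+\infty .
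\]
Then there are orientation preserving bilipschitz homeomorphisms $\Psi_k$ of $\Sigma$ such that $f_k:=\bP_k\circ\Psi_k$ satisfies $\Lip f_k\le C(\Sigma,g_0,M)\,{\mathcal L}$. Along a subsequence the following holds.
\begin{itemize}
\item[i)] $f_k$ converges uniformly to a Lipschitz map $f_\infty:\Sigma\to M$.
\item[ii)] $V(\bP_k)\rightharpoonup V(f_\infty)$. In particular $\Area(\bP_k)\to\Area(f_\infty)$, and the currents converge.
\item[iii)] If $\int|\bH_k|^p\,dvol_{g_k}$ is bounded for some $p>1$ and $f_\infty$ is not constant, then there are no necks: $f_\infty(\Sigma)=\spt\|V(f_\infty)\|$.
\item[iv)] Let $\Sigma=\Sp^2$ and let the $\bP_k$ be conformal. There are at most countably many sequences $m^i_k\in{\mathcal M}^+(\Sp^2)$ such that $\bP_k\circ m^i_k\to\xi^i$ weakly in $W^{1,2}$ and strongly in $W^{1,q}$ for $q<2$. Each $\xi^i$ is nonconstant, continuous and weakly conformal, $\Delta\xi^i$ is a finite measure, and
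\[
V(f_\infty)=\sum_iV(\xi^i).
\]
Under the assumptions of iii), $f_\infty(\Sp^2)$ is the closure of $\bigcup_i\xi^i(\Sp^2)$. \hfill$\Box$
\end{itemize}
\end{Th}

For $\Sigma=\Sp^2$ we can compose $\Psi_k$ with a rotation so that it fixes the base point. Hence, if all the $\bP_k$ lie in one class of $\pi_2(M,x_0)$, so does $f_\infty$.

\begin{Rm}
The exponents are optimal (Section \ref{s-ex}): i) fails for every $p<1$, iii) fails for $p=1$, and there can be infinitely many bubbles for every $p<2$. For $p\ge2$ the finiteness and the $W^{2,2}$ regularity of the bubbles are given by \cite{MR,CL}, and we do not reprove them. We prove iv) only for spheres, the setting of Theorem \ref{th-MR}. \hfill$\Box$
\end{Rm}

Theorem \ref{th-main} rests on an a priori estimate for a single surface.

\begin{Th}\label{th-lip}
For every $\bP\in{\mathcal F}^1_\Sigma$ there is an orientation preserving bilipschitz homeomorphism $\Psi$ of $\Sigma$ such that
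\[
\Lip(\bP\circ\Psi)\le C(\Sigma,g_0)\int_\Sigma|\bH|\,dvol_g .
\]
The constant does not depend on $n$ or on the conformal class of $\bP$. \hfill$\Box$
\end{Th}

To our knowledge this is new even with $(\Area\cdot\int|\bH|^2)^{1/2}$ on the right. In \cite{MR}, for instance, only the limit is shown to be Lipschitz. For a fixed genus the estimate strengthens the bounds of Michael and Simon \cite{MS} for the area and of Topping \cite{To1} for the intrinsic diameter, both of which enter the proof. For the recent sharp bounds on the extrinsic diameter see \cite{To2,Miu}.

The proof is intrinsic and uses only an isoperimetric inequality. Lytchak, Wenger and Young \cite{LWY} showed that a quadratic isoperimetric inequality gives $\alpha$-H\"older fillings, for all $\alpha<1$, in a large class of metric spaces, and they left the Lipschitz case open. We also fill discs by repeated subdivision. Such a procedure normally loses a constant factor at each step. The new ingredient, which removes this loss, is the planar packing Lemma \ref{lm-pack}. We apply it here only to Riemannian surfaces.

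\medskip

The paper is organized as follows. Section 2 reduces Theorem \ref{th-lip} to a statement on Riemannian metrics. In Section 3 we show how to enlarge the holes of a partial parametrization. In Section 4 we parametrize discs, and in Section 5 closed surfaces. Section 6 contains the proof of Theorem \ref{th-main}, and Section 7 the examples.

\section{The isoperimetric inequality and the control of the inradius.}

A {\it domain} is an open subset of $\Sigma$ bounded by finitely many disjoint piecewise smooth Jordan curves, possibly none. Length is denoted by $\ell$. To $\bP\in{\mathcal F}^1_\Sigma$ we associate the measure $\mu:=2|\bH|\,dvol_g$. The two lemmas of this section are essentially known. We follow the arguments of Simon and Topping given in \cite{To1}.

\begin{Lm}\label{lm-iso}
For $\bP\in{\mathcal F}^1_\Sigma$ and every domain $U$ one has $2\pi\Area_g(U)\le(\ell_g(\p U)+\mu(U))^2$.
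\end{Lm}
\begin{proof}
Let $\sigma$ be the sum of $\mu|_U$ and the length measure of $\p U$, and let $X$ be a smooth vector field on $\R^n$. Test the equation for $\bP$ with $X(\bP)\min\{1,\dist_{g_*}(\cdot,\Sigma\setminus U)/t\}$ and let $t\to0$. Since $w$ is continuous, we get
\[
\int_U{\rm div}_{\bP}X\,dvol_g\le\int|X(\bP)|\,d\sigma .
\]
Fix $y\in\R^n$ and put $d_\ep(x)=(|x-y|^2+\ep^2)^{1/2}$. On any $2$-plane the fields $(x-y)/d_\ep$ and $(x-y)/d_\ep^2$ have divergence at least $1/d_\ep$ and $2\ep^2/d_\ep^4$ respectively. Letting $\ep\to0$ gives
\[
\int_U\frac{dvol_g}{|\bP-y|}\le\sigma(\Sigma),\qquad 2\pi\le\int\frac{d\sigma}{|\bP-y|}.
\]
The second inequality holds, by Fatou's lemma, when $y=\bP(x)$ and $x\in U$ is a point where $\bP$ has a nonzero conformal differential. Integrate it over such $x$ with respect to $dvol_g$ and use the first.
\end{proof}

Now let $g$ be a smooth metric on $\Sigma$, $\mu$ a finite absolutely continuous measure, and $\kappa\ge1$. We consider the condition
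\begin{equation}\label{I}
\Area(U)^{1/2}\le\kappa\,s(U)\quad\mbox{for all domains }U,\qquad\mbox{where } s(U):=\ell(\p U)+\mu(U).
\end{equation}

\begin{Lm}\label{lm-rad}
If (\ref{I}) holds, then for every open set $U$ with $\p U\neq\emptyset$ and every $x\in U$,
\[
\dist(x,\p U)\le C_\kappa\big(\Area(U)^{1/2}+\mu(U)\big).
\]
In particular $\diam(\Sigma,g)\le C_\kappa\,\mu(\Sigma)$.
\end{Lm}
\begin{proof}
Put $r=\dist(x,\p U)$ and $\delta=1/(16\kappa^2)$. Let $y$ lie on the first half of a shortest geodesic from $x$ to $\p U$, so that $B_{r/2}(y)\subset U$. Set $v(\rho)=\Area(B_\rho(y))$.

Suppose that $\mu(B_\rho(y))<\delta\rho$ for all $\rho\le r/2$. By approximation (\ref{I}) extends to sets of finite perimeter, so $v^{1/2}\le\kappa(v'+\delta\rho)$ almost everywhere. Thus $(v^{1/2})'\ge1/(4\kappa)$ as long as $v^{1/2}\ge\rho/(8\kappa)$. Since $v\sim\pi\rho^2$ near $0$, we obtain $\Area(U)^{1/2}\ge r/(8\kappa)$.

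Otherwise every such $y$ is the center of a ball $B_\rho(y)\subset U$ of measure at least $\delta\rho$. Vitali's covering lemma then gives $r/2\le10\mu(U)/\delta$. For the diameter, take for $U$ the complement of a point.
\end{proof}

Theorem \ref{th-lip} is a consequence of the following statement, proved in Sections 3 to 5.

\begin{Th}\label{th-int}
If (\ref{I}) holds, there is an orientation preserving bilipschitz homeomorphism $\Psi:(\Sigma,g_0)\to(\Sigma,g)$ with $\Lip\Psi\le C(\Sigma,g_0,\kappa)\,\mu(\Sigma)$. \hfill$\Box$
\end{Th}

\begin{proof}[Proof of Theorem \ref{th-lip}]
Let $N$ be a smooth isometric embedding of $(\Sigma,g_*)$ into a Euclidean space. The map $(\bP,\ep N)$ is in ${\mathcal F}^1_\Sigma$, with factor $w_\ep=(w^2+\ep^2)^{1/2}$ and measure $\mu_\ep\le\mu+C_N\,\ep\,dvol_{g_*}$. Choose a smooth $\tilde w$ with $w_\ep\le\tilde w\le2w_\ep$. By Lemma \ref{lm-iso}, the metric $\tilde g=\tilde w^2g_*$ and the measure $\mu_\ep$ satisfy (\ref{I}) with $\kappa=1$. The map $\bP$ is $1$-Lipschitz on $(\Sigma,\tilde g)$, and $\mu_\ep(\Sigma)\le2\mu(\Sigma)$ for small $\ep$. Now apply Theorem \ref{th-int}.
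\end{proof}

Applying Lemma \ref{lm-rad} to $\tilde g$ and letting $\ep\to0$, we also get, for $\bP\in{\mathcal F}^1_\Sigma$ and $x\in U$ as in that lemma,
\begin{equation}\label{rad}
\dist\big(\bP(x),\bP(\p U)\big)\le C\big(\Area_g(U)^{1/2}+\mu(U)\big).
\end{equation}

\section{A ``hole expansion'' procedure.}

In this section $C$ denotes absolute constants, $D$ is the closed unit disc and $Q=[-2,2]^2$. A {\it disc} in $(\Sigma,g)$ is a closed topological disc whose boundary is piecewise smooth and has no cusps. A continuous surjection between compact spaces is {\it monotone} if its fibers are connected. Compositions of monotone maps are monotone. For a disc $\Omega$ we set
\[
\la(\Omega):=\inf\big\{\Lip F:\ F:D\to\Omega\mbox{ monotone},\ F|_{\p D}\mbox{ a constant speed parametrization of }\p\Omega\big\}.
\]

\begin{Rm}\label{rm-ring}
Let $b:\p D\to\p\Omega$ be monotone with speed at most $K$. Interpolate linearly between the lift of its arclength coordinate and a linear function. This gives a monotone $CK$-Lipschitz map of $\{1/2\le|z|\le1\}$ onto $\p\Omega$, equal to $b$ on one circle and of constant speed on the other. Hence $b$ extends to a monotone map $D\to\Omega$ with Lipschitz constant at most $C(K+\la(\Omega))$. Conversely, if $b$ has a monotone $K$-Lipschitz extension $D\to\Omega$, then $\la(\Omega)\le CK$. \hfill$\Box$
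\end{Rm}

The goal of this section is the next lemma. It is essential that the constant in front of the last term is absolute.

\begin{Lm}\label{lm-hole}{\bf[Hole expansion lemma]}
Let $F:Q\to\Omega$ be a monotone map onto a disc, sending $\p Q$ homeomorphically onto $\p\Omega$. Let $T_1,\dots,T_N\subset Q$ be polygons with disjoint interiors, each the image of a round disc under an $A$-bilipschitz map. Assume that $F$ maps each $T_i$ homeomorphically onto a disc $\Omega_i$, and that it multiplies the length of paths in $Q\setminus\bigcup\inte T_i$ by at most $K$. Then
\[
\la(\Omega)\le CA^2K+C\Big(\sum_i\la(\Omega_i)^2\Big)^{1/2}.
\]
\end{Lm}

We first treat holes reduced to points.

\begin{Lm}\label{lm-pack}{\bf[Packing lemma]}
Let $x_1,\dots,x_N\in Q$ be distinct, let $R_i>0$ satisfy $\sum R_i^2\le1$, and let $\ep>0$. There are points $z_i$ and a bilipschitz homeomorphism $P$ of $\R^2$ such that
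\[
\Lip P\le4,\qquad|P-{\rm id}|\le66,\qquad P\big(B_{R_i/4}(z_i)\big)\subset B_\ep(x_i)\quad\mbox{for all }i.
\]
Moreover $P(z)=z-c\,z/|z|$ for $|z|\ge500$, with a constant $c$.
\end{Lm}

\begin{proof}
We proceed in rounds $q=1,2,\dots$ At the start of round $q$ we have a set $I_q$ of indices with
\begin{equation}\label{act}
\sum_{i\in I_q}R_i^2\le16^{1-q},
\end{equation}
and distinct points $y_i\in B_{100}$, $i\in I_q$. In the first round all indices are present and $y_i=x_i$. Put
\[
\rho_i=2^qR_i,\qquad\rho=8\Big(\sum_{i\in I_q}\rho_i^2\Big)^{1/2}\le32\cdot2^{-q}.
\]

{\it Step 1: fibers of large area.} By Brenier's theorem \cite{Br}, there is a convex function $u$ whose gradient sends Lebesgue measure on $B_\rho$ to $\sum_{I_q}64\pi\rho_i^2\,\delta_{y_i}$. The function $\phi(y)=\sup_{|x|<\rho}(x\cdot y-u(x))$ is convex and $\rho$-Lipschitz, and $|\p\phi(y_i)|\ge64\pi\rho_i^2$. Normalize $\phi(0)=0$ and replace $\phi$ by $\max\{\phi,2\rho|y|-300\rho\}$. This does not change $\phi$ in $B_{100}$, and makes it equal to the second function outside $B_{300}$.

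The resolvent $X_q=({\rm id}+\p\phi)^{-1}$ is everywhere defined and $1$-Lipschitz, and it satisfies $\langle X_q(z)-X_q(z'),z-z'\rangle\ge0$ \cite{Mi}. It moves points by at most $2\rho$, and equals $z-2\rho z/|z|$ for $|z|>300+2\rho$. Its fibers $Z_i=X_q^{-1}(y_i)=y_i+\p\phi(y_i)$ are disjoint, and $|Z_i|\ge64\pi\rho_i^2$.

{\it Step 2: random centers.} Choose $\zeta_i\in Z_i$ uniformly and independently. Call $i$ {\it bad} if there is $j\ne i$ with $\rho_j\ge\rho_i$ and $|\zeta_i-\zeta_j|\le2\rho_j$, and {\it good} otherwise. Conditioning on $\zeta_j$ and using that the $Z_i$ are disjoint, we find
\[
{\mathbb E}\sum_{i\ {\rm bad}}|Z_i|\le\sum_j{\mathbb E}\sum_{i\ne j}\big|Z_i\cap B_{2\rho_j}(\zeta_j)\big|\le4\pi\sum_j\rho_j^2 .
\]
So for some choice of the $\zeta_i$, the set $I_{q+1}$ of bad indices satisfies $\sum_{I_{q+1}}R_i^2\le\frac1{16}\sum_{I_q}R_i^2$. This is (\ref{act}) for $q+1$. The balls $B_{\rho_i}(\zeta_i)$ with $i$ good are disjoint.

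{\it Step 3: collapse.} Let $Y_q$ be the identity outside these balls. In each of them let it be the radial map that sends the radius $t$ to $(t-R_i)^+/(1-2^{-q})$. Then $\Lip Y_q\le(1-2^{-q})^{-1}$ and $|Y_q-{\rm id}|\le4^{1-q}$. For good $i$, the map $X_qY_q$ sends $B_{R_i}(\zeta_i)$ to $y_i$. For bad $i$, the point used in the next round is any preimage of $y_i$ under $X_qY_q$. The sum of all displacements is at most $64+4/3$, so these points stay in $B_{100}$.

By (\ref{act}) the procedure stops after a finite number $q_0$ of rounds. Put $P_0=X_1Y_1\cdots X_{q_0}Y_{q_0}$. Any block of consecutive factors is onto, and has Lipschitz constant at most $\prod_q(1-2^{-q})^{-1}<4$. If $i$ is good in round $q$, let $z_i$ be a preimage of $\zeta_i$ under the factors of the later rounds. Then $P_0(B_{R_i/4}(z_i))=\{x_i\}$.

Finally replace each factor $W$ by $(1-t)W+t\,{\rm id}$. These maps are bilipschitz homeomorphisms, obey the same bounds and have the same form at infinity. For small $t>0$ their composition is the required $P$.
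\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-hole}]
Put $\Theta=(\sum\la(\Omega_i)^2)^{1/2}$. We may assume $0<\Theta<\infty$. Let $\beta_i:\ov B_{r_i}\to T_i$ be $A$-bilipschitz. Apply Lemma \ref{lm-pack} with $x_i=\beta_i(0)$, with $R_i=\la(\Omega_i)/\Theta$, and with $\ep$ so small that $B_\ep(x_i)\subset\beta_i(B_{r_i/2})$. Let $\Pi$ be the nearest point projection onto $Q$. The map
\[
G_0=F\circ\Pi\circ P:\ov B_{500}\longrightarrow\Omega
\]
is monotone, and so are its boundary values. Outside the Jordan domains $U_i=P^{-1}(T_i)$ it multiplies lengths by at most $4K$. We shall redefine it inside each $U_i$.

Fix $i$ and drop it from $U_i,z_i,r_i,R_i,\beta_i$. Put $\rho=\dist(z,\p U)\ge R/4$ and $l=\ell(\p\Omega_i)$. Then
\begin{equation}\label{len}
l\le2\pi AKr,\qquad l\le2\pi\la(\Omega_i)\le8\pi\Theta\rho .
\end{equation}
On $\p U$ write $G_0=c\circ\theta$, where $c:\R/l\Z\to\p\Omega_i$ is an arclength parametrization and $\theta$ increases in the positive direction.

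{\it Step 1: an estimate on the boundary.} Give the universal cover of the annulus ${\mathcal A}=U\setminus B_{\rho/2}(z)$ its length metric $d$. Lift $\theta$ to a real function $\tilde\theta$ on the line lying over $\p U$. We claim that on this line
\begin{equation}\label{bd}
|\tilde\theta(a)-\tilde\theta(a')|\le K_1\,d(a,a'),\qquad K_1:=C(A^2K+\Theta).
\end{equation}
Consider a path of length $t$ from $a$ to $a'$.

If $t\le r/(10A)$, its image under $\beta^{-1}\circ P$ has length at most $4At$ and stays in $\{|x|\ge3r/5\}$. Radial projection deforms this image into a path in $\p B_r$ of length at most $7At$. The deformation avoids $\beta^{-1}(P(z))$, so it pulls back to a homotopy in $U\setminus\{z\}$ with fixed endpoints. Hence the left side of (\ref{bd}) is at most $7A^2Kt$.

If $t>r/(10A)$, take the radial segment in ${\mathcal A}$ that ends at a point of $\p U$ nearest to $z$. Its lifts cut the cover into pieces, along each of which $\tilde\theta$ increases by $l$. The function $\arg(\cdot-z)$ is $2/\rho$-Lipschitz on the cover, so the path meets at most $1+t/(\pi\rho)$ lifts. The left side of (\ref{bd}) is then at most $l\,(2+t/(\pi\rho))$, and (\ref{len}) proves the claim.

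{\it Step 2: extension.} McShane's formula $\tilde\theta(x)=\inf_a\{\tilde\theta(a)+K_1d(a,x)\}$ is compatible with deck transformations. It therefore extends $\theta$ to ${\mathcal A}$ with $|d\theta|\le K_1$. On $\p B_{\rho/2}(z)$ this map differs from $\frac l{2\pi}\arg(\cdot-z)$ by a real function of oscillation at most $CK_1\rho$. By linear interpolation we extend $\theta$ to ${\mathcal A}'=U\setminus B_{\rho/4}(z)$, with $|d\theta|\le CK_1$ and with constant speed on the inner circle.

{\it Step 3: monotonicity.} Consider the maps ${\mathcal A}'\to\R/l\Z$ homotopic to $\theta$ relative to the boundary and obeying the same gradient bound. Replace $\theta$ by one of least Dirichlet energy among them. Its lift $\tilde\theta$ increases along both sides of the covering strip and tends to $\pm\infty$ at the two ends.

For each $t$, one component of $\{\tilde\theta>t\}$ contains the positive end and all points of this set on the boundary of the strip. Any other component $W$ is bounded and avoids the boundary. It is disjoint from its translates: if it met a positive translate it would contain it, and be unbounded. Setting $\tilde\theta=t$ on $W$, and accordingly on the translates, would lower the energy. So $\{\tilde\theta>t\}$ is connected, and likewise $\{\tilde\theta<t\}$.

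Adding the two ends makes the strip a closed disc. The sets $\{\tilde\theta\ge t\}$ and $\{\tilde\theta\le t\}$ are decreasing intersections of continua, hence continua, and they cover this disc. By unicoherence their intersection is connected. Thus $\theta$ is monotone.

{\it Step 4: filling.} Define $G=c\circ\theta$ on ${\mathcal A}'$. On $\ov B_{\rho/4}(z)$ let $G$ be a rescaled, almost optimal map from the definition of $\la(\Omega_i)$, rotated or reflected so that the boundary values match. Its Lipschitz constant is at most $8\la(\Omega_i)/\rho\le32\Theta$.

Do this for all $i$, and put $G=G_0$ elsewhere. Then $\Lip G\le CK_1$. Since $F$ is monotone, $G_0^{-1}(\inte\Omega_i)=\inte U_i$, so the fibers of $G$ over $\inte\Omega_i$ are connected. Any other fiber of $G$ is the union of the fiber of $G_0$ and of connected sets meeting it. Hence $G$ is monotone, and Remark \ref{rm-ring} concludes the proof.
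\end{proof}

\section{Domain decomposition and the parametrization of discs.}

We now assume (\ref{I}) and prove the following.

\begin{Prop}\label{pr-disc}
Every disc $\Omega\subset\Sigma$ satisfies $\la(\Omega)\le C_\kappa\,s(\Omega)$.
\end{Prop}

The proof combines two decompositions. The first makes $\mu$ small on each piece, and the second makes the boundaries short. In both, the $\Omega_i$ are finitely many discs in $\Omega$ with disjoint interiors, and they satisfy
\begin{equation}\label{rec}
\la(\Omega)\le C_\eta\,s(\Omega)+C_0\Big(\sum_i\la(\Omega_i)^2\Big)^{1/2}.
\end{equation}
Here $C_0\ge1$ is absolute, and $C_\eta$ depends only on $\kappa$ and on a parameter $\eta\in(0,1)$. Other constants may depend on $\kappa$.

\begin{Lm}\label{lm-split}{\bf[Splitting lemma]}
For every $\Omega$ and $\eta$ there are discs $\Omega_i$ satisfying (\ref{rec}), with $\mu(\Omega_i)\le\eta\,\mu(\Omega)$ and $\sum s(\Omega_i)^2\le C_\eta\,s(\Omega)^2$.
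\end{Lm}

\begin{proof}
We may assume $\mu(\Omega)>0$. We first find an arc of length at most $Cs(\Omega)$ that cuts $\Omega$ into two discs, each of measure at most $0.99\,\mu(\Omega)$.

Identify $\Omega$ conformally with $D$. The identification is smooth up to the boundary, except at the corners. Choose $r$ such that the largest measure of a Euclidean ball of radius $r$ is $\mu(\Omega)/100$, and let $B_r(x)$ realize it. For $r<t<2r$ the measure of $B_t(x)$ lies between $\mu(\Omega)/100$ and $\mu(\Omega)/4$. By the Cauchy--Schwarz inequality, the curve $D\cap\p B_t(x)$ has $g$-length at most $4\Area(\Omega)^{1/2}\le Cs(\Omega)$ for a set of $t$ of positive measure. Take a generic such $t$.

If the circle crosses $\p D$, this curve is the required arc. Otherwise Lemma \ref{lm-rad} gives a simple arc of length at most $Cs(\Omega)$ from the circle to $\p\Omega$, outside $B_t(x)$. We then cut off the union of $B_t(x)$ and a thin band around this arc.

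Repeat the cut in each piece of positive measure, $q$ times, where $0.99^q\le\eta$. We obtain a decomposition into at most $2^q$ discs $\Omega_i$, with edges of total length at most $C_\eta s(\Omega)$. Only finitely many combinatorial types can occur. For each of them fix a model decomposition of $Q$ into polygons. Let $F:Q\to\Omega$ be a homeomorphism that respects the decompositions and has constant speed on each edge. Lemma \ref{lm-hole} applies with $A\le C_\eta$ and $K\le C_\eta s(\Omega)$.
\end{proof}

\begin{Lm}\label{lm-short}{\bf[Shortening lemma]}
For every $\Omega$ and $\eta$ there are discs $\Omega_i$ satisfying (\ref{rec}), with $\sum\ell(\p\Omega_i)^2\le\eta\,s(\Omega)^2$.
\end{Lm}

\begin{proof}
Write $s=s(\Omega)$ and $l=\ell(\p\Omega)$. Round off the corners inside a thin collar of $\p\Omega$. This gives a smooth disc $\Omega'\subset\Omega$ with $s(\Omega')\le2s$, and the collar is the image of a ring under a $Cl$-Lipschitz homeomorphism. By Remark \ref{rm-ring}, $\la(\Omega)\le C(l+\la(\Omega'))$ with $C$ absolute. So we may assume that $\p\Omega$ is smooth.

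{\it Step 1: a parametrization of finite energy.} Stretch a thin collar of $\p\Omega$ to get a smooth metric $g^+\ge g$ on $\Omega$, of area at most $Cs^2$, in which the collar is a flat cylinder of circumference and height $2l$. Let $\phi:D\to(\Omega,g^+)$ be a conformal diffeomorphism with $\phi(0)$ outside the cylinder, and write $\phi^*g^+=w^2|dz|^2$.

Identify the cylinder conformally with $\{e^{-2\pi}\le|\zeta|\le1\}$. By reflection, $\phi^{-1}$ extends to a univalent function on $\{e^{-2\pi}<|\zeta|<e^{2\pi}\}$ that preserves the unit circle. The modulus of its derivative has mean value $1$ on that circle. By Koebe's theorems this modulus is comparable to $1$ on $\{1/2\le|\zeta|\le2\}$, and the image of this ring contains a neighborhood of $\p D$ of absolute width $c$. Hence $w\le Cl$ for $1-c\le|z|\le1$.

Extend $\phi$ and $w$ to $Q$, constant along rays outside $D$. Then $\phi:Q\to\Omega$ is monotone, $w$ is continuous, $|d\phi|_g\le w$, and $\int_Qw^2\le Cs^2$.

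{\it Step 2: choice of a level.} Let $w^*$ be the maximal function of $w{\bf 1}_Q$. We have $w,w^*\le C_1s$ on $Q\cap\{|z|\ge1-c/2\}$. With $\Lambda_j=2^jC_1s$, the maximal theorem gives
\[
\sum_{j\ge0}\Lambda_j^2\,|\{w^*>\Lambda_j\}|\le C\int(w^*)^2\le Cs^2 .
\]
So, given $\eta_1>0$, there is a level $\Lambda$ with $C_1s\le\Lambda\le C_{\eta_1}s$ such that the set $E=Q\cap\{w^*>\Lambda\}$ satisfies
\begin{equation}\label{lev}
\Lambda^2|E|\le\eta_1s^2 .
\end{equation}
Note that $E\subset\inte D$, and that $w\le\Lambda$ on $Q\setminus E$.

{\it Step 3: a mesh.} Take a dyadic number $\delta<1$ so small that $w$ oscillates by at most $\Lambda$ on sets of diameter $20\delta$. Starting from $Q$, divide a square $S$ of side $r$ into four whenever $r>\delta$ and $\dist(S,Q\setminus E)\le10r$. The sides of two touching final squares differ by a factor at most $2$. Indeed, if $S$ touched a final square of side at most $r/4$, the parent of the latter would give $\dist(S,Q\setminus E)\le6r$, and $S$ would have been divided.

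Call a final square {\it bad} if $\dist(S,Q\setminus E)>10r$, and {\it good} otherwise. A good square has side $\delta$, so $w\le2\Lambda$ on $3S\cap Q$. A bad square satisfies $3S\subset E$. Since its parent was divided, it lies within $23r$ of a point where $w^*\le\Lambda$. Therefore $\int_{3S}w\le C\Lambda r^2$.

Triangulate each square by joining its center to all mesh vertices on its boundary. Move each vertex not on $\p Q$, independently and uniformly, within a ball whose radius is a small absolute multiple of the side of an adjacent square. The result is a triangulation of $Q$ with angles bounded below, and the triangles coming from $S$ stay in $3S$.

Let $e$ be an edge coming from a bad square $S$. Both of its endpoints are random, so each point of $e$ has a distribution of density at most $C/r^2$. Hence ${\mathbb E}\int_ew\le C\Lambda r$, and the event $\int_ew>C_2\Lambda r$ has probability at most $C/C_2$. This event is independent of the family of all the others, apart from a bounded number $d$ of them. The Lov\'asz local lemma \cite{AS} says that such events can all be avoided if their probabilities are at most $1/(4d)$. So, with $C_2$ a large constant, we can place the vertices so that $\int_ew\le C_2\Lambda r$ for all these edges.

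{\it Step 4: conclusion.} Let $T_i$ be the triangles coming from bad squares, and put $\Omega_i=\phi(T_i)$. These are discs, since $T_i\subset\inte D$. By (\ref{lev}),
\[
\sum\ell(\p\Omega_i)^2\le C\Lambda^2|E|\le C\eta_1s^2,
\]
which is at most $\eta s^2$ for a suitable $\eta_1$. Let $F=\phi$ on the other triangles. On the remaining edges reparametrize $\phi$ with constant speed, and extend these reparametrizations to homeomorphisms of the $T_i$. Lemma \ref{lm-hole} applies to the resulting map $F$, with $A$ absolute and $K=C\Lambda$.
\end{proof}

To start the induction we use the following theorem of Kovalev \cite[Theorem 1.1]{Ko}.

\medskip
\noindent(K) {\it A bilipschitz embedding $b:\p D\to\R^2$ extends to a bilipschitz embedding of $D$ with Lipschitz constant at most $2\cdot10^{14}\Lip b$.}

\begin{proof}[Proof of Proposition \ref{pr-disc}]
There is $s_0>0$, depending on $g$, such that every disc with $s(\Omega)\le s_0$ lies in a ball that is $2$-bilipschitz to a Euclidean one. Indeed its boundary is short, and its area is small by (\ref{I}). For such discs (K) gives $\la(\Omega)\le C_3s(\Omega)$ with $C_3$ absolute.

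Fix $\eta$ with $2C_0^2\sqrt\eta=1/2$. Given any $\Omega$, apply Lemma \ref{lm-split} with this $\eta$. Then apply Lemma \ref{lm-short} to each piece, with parameter $\eta/C_\eta$. The resulting discs $\Omega_{ij}$ satisfy
\[
\sum\mu(\Omega_{ij})^2\le\eta\,\mu(\Omega)^2,\qquad\sum\ell(\p\Omega_{ij})^2\le\eta\,s(\Omega)^2 .
\]
Thus $\sum s(\Omega_{ij})^2\le4\eta\,s(\Omega)^2$, and in particular $s(\Omega_{ij})\le s(\Omega)/2$. Using (\ref{rec}) twice, we get
\[
\la(\Omega)\le C_4\,s(\Omega)+C_0^2\Big(\sum\la(\Omega_{ij})^2\Big)^{1/2},
\]
where $C_4$ depends only on $\kappa$. Put $L=\max\{C_3,2C_4\}$. If $\la\le Ls$ for all discs with $s\le2^qs_0$, then for $s(\Omega)\le2^{q+1}s_0$ we obtain $\la(\Omega)\le(C_4+L/2)\,s(\Omega)\le Ls(\Omega)$. The proposition follows by induction on $q$.
\end{proof}

\section{Closed surfaces and the proof of Theorem \ref{th-int}.}

We recall that, for all small $\tau$, a closed Riemannian surface has a geodesic triangulation with sides comparable to $\tau$ and angles bounded below, with absolute constants. One may take a Delaunay triangulation of a maximal $\tau$-separated set. We call this a triangulation {\it at scale $\tau$}. Theorem \ref{th-int} follows from the next two lemmas, after composing if necessary with a fixed orientation reversing diffeomorphism.

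\begin{Lm}
If (\ref{I}) holds, there is a monotone map $(\Sigma,g_0)\to(\Sigma,g)$ with Lipschitz constant at most $C(\Sigma,g_0,\kappa)\,\mu(\Sigma)$.
\end{Lm}
\begin{proof}
Let $\gamma$ be the genus. In a triangulation of $(\Sigma,g)$ at a small scale, take a spanning tree of shortest edge paths from a root. By Lemma \ref{lm-rad} these paths have length at most $C_\kappa\mu(\Sigma)$. Take also a spanning tree of the dual graph that does not cross the first tree. Exactly $2\gamma$ edges are left over. Together with the paths from the root to their endpoints, they form a graph whose complement is an open disc.

Thicken the union of these paths to a disc, and the $2\gamma$ edges to bands. With the complementary region, this decomposes $\Sigma$ into $2\gamma+2$ discs of total boundary length at most $C_\kappa(\gamma+1)\mu(\Sigma)$. Finitely many combinatorial types can occur. For each, fix a model in $(\Sigma,g_0)$ whose faces are bilipschitz to $D$. Map the edges with constant speed, and fill the faces by Proposition \ref{pr-disc} and Remark \ref{rm-ring}.
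\end{proof}

\begin{Lm}{\bf[Straightening lemma]}
If there is a monotone $L$-Lipschitz map $(\Sigma,g_0)\to(\Sigma,g)$, then there is a bilipschitz homeomorphism with Lipschitz constant at most $CL$, where $C$ is absolute.
\end{Lm}
\begin{proof}
By Youngs' theorem \cite{Yo}, a monotone map of a closed surface onto itself is a uniform limit of homeomorphisms. Let ${\mathcal T}$ triangulate $(\Sigma,g_0)$ at a small scale $\delta$, and let ${\mathcal T}^*$ be its trivalent dual graph. Choose a homeomorphism $h$ within $L\delta$ of the given map. The faces of the graph $h({\mathcal T}^*)$ have diameter at most $\ep=CL\delta$.

Let ${\mathcal R}$ triangulate $(\Sigma,g)$ at scale $\tau=C'\ep$. Fix a small absolute $a$ such that the balls $B_{3a\tau}(p)$ about the vertices $p$ of ${\mathcal R}$ are disjoint and meet only the edges at $p$. Then fix $C'$ so large that $\ep<a\tau/10$ and that, outside the balls $B_{a\tau}(p)$, the closed $\ep$-neighborhoods of the edges are disjoint. Let $\Gamma$ be the graph formed by the circles $\p B_{a\tau}(p)$ and the parts of the edges of ${\mathcal R}$ outside them.

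{\it Step 1: we may assume $\Gamma\subset h({\mathcal T}^*)$.} For each $p$, take the union of the closed faces of $h({\mathcal T}^*)$ that meet $\ov B_{a\tau}(p)$, and fill in its holes. As the graph is trivalent, this is a closed disc $D_p$ bounded by a cycle, and $B_{a\tau}(p)\subset D_p\subset\ov B_{a\tau+\ep}(p)$. For each edge $pq$ of ${\mathcal R}$, the boundaries of the faces meeting it contain a simple path from $\p D_p$ to $\p D_q$ whose interior avoids these discs.

These paths are disjoint. Their initial parts cross the annulus $\ov B_{2a\tau}(p)\setminus\inte D_p$ and end near the corresponding edges. So they leave $\p D_p$ in the same cyclic order as the edges leave $p$. The paths and the cycles $\p D_p$ therefore form a graph $\Gamma'$ isomorphic to $\Gamma$, with the same cyclic orders at the vertices. The faces of $\Gamma$ are discs, and by the Euler characteristic so are those of $\Gamma'$. Hence a homeomorphism of $\Sigma$ carries $\Gamma'$ onto $\Gamma$, and we compose $h$ with it.

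{\it Step 2: short edges.} Each edge of ${\mathcal T}$ meets ${\mathcal T}^*$ once, so its image now meets $\Gamma$ at most once. Each face of $\Gamma$ has a piecewise smooth, $C$-bilipschitz chart onto a Euclidean disc of radius $\tau$. In this chart the image of the $1$-skeleton of ${\mathcal T}$ is a finite graph that meets the boundary only in some of its endpoints. By Schoenflies' theorem we can modify $h$ inside the face so that this graph is polygonal, and radial near the boundary. A radial homeomorphism then makes all of it, except the radial legs, as short as we please. After this, every edge of ${\mathcal T}$ has an image of length at most $C\tau$.

{\it Step 3: extension.} The image of a triangle $T$ of ${\mathcal T}$ lies in at most three faces of $\Gamma$, since $T\setminus{\mathcal T}^*$ has three components. So it has diameter at most $C\tau$, and for small $\delta$ it lies in a $2$-bilipschitz chart. Reparametrize the edges with constant speed. On $\p T$ we obtain a bilipschitz embedding with Lipschitz constant at most $C\tau/\delta\le CL$. Extend it by (K) to a map of $T$ onto $h(T)$. These extensions fit together into the required homeomorphism.
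\end{proof}

\section{The area identity, the bubbles and the proof of Theorem \ref{th-main}.}

The Lipschitz bound and i) follow from Theorem \ref{th-lip} and the Arzel\`a--Ascoli theorem. We denote by $\nu_k$ the area measure of $\bP_k$ and by $\mu_k$ its measure $2|\bH_k|\,dvol_{g_k}$, computed in $\R^n$. We keep these names for their pull-backs, and we pass to subsequences without further mention.

\subsection{Convergence of the area}

\begin{proof}[Proof of ii)]
In the parametrization $f_k$ we have $\nu_k\rightharpoonup\vartheta\,dvol_{g_0}$ with $\vartheta$ bounded, and $\mu_k\rightharpoonup\mu$. By weak continuity of minors $Jf_k\rightharpoonup Jf_\infty$, so $\vartheta\ge|Jf_\infty|$. It suffices to prove the reverse inequality. Indeed, if vector measures converge weakly and their total masses converge, then so do the integrals of continuous $1$-homogeneous functions of them (Reshetnyak's theorem, \cite[Theorem 2.39]{AFP}). Together with i), this gives ii).

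Almost every $x$ is a point of differentiability of $f_\infty$ and a Lebesgue point of $\vartheta$, and satisfies $\mu(\ov B_r(x))=O(r^2)$. In normal coordinates at such a point put
\[
u_j(z)=r_j^{-1}\big(f_{k_j}(x+r_jz)-f_\infty(x)\big),\qquad z\in D,
\]
where $r_j\to0$ and $k_j\to\infty$ fast enough. The $u_j$ are uniformly Lipschitz and converge uniformly to $T=df_\infty(x)$. Their area measures $A_j$ converge weakly to $\vartheta(x)\,dz$. Give $D$ the conformal structure that makes $u_j$ conformal, so that $D$ is a bilipschitz Jordan domain in a Riemann surface. Write $\|\cdot\|$ for the $L^2$ norm of $1$-forms in this structure. Then $\|du_j\|$ is bounded, and $\Delta u_j$ has total mass $\ep_j=O(r_j)$.

Suppose first that $T$ has rank at most $1$. Let $u_j^\perp$ be the component of $u_j$ orthogonal to a line containing the image of $T$. In the induced metric $|du_j^\perp|^2\ge1$. For $\chi\in C_c^\infty(\inte D)$ with $0\le\chi\le1$ we also have $|d\chi|\,dA_j=|du_j(\nabla^\perp\chi)|\,dz$. Testing the equation with $\chi u_j^\perp$ gives
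\[
\int\chi\,dA_j\le\|u_j^\perp\|_{L^\infty}\Big(\ep_j+C\int|\nabla\chi|\,dz\Big)\longrightarrow0 .
\]
So $\vartheta(x)=0$.

Suppose now that $T$ has rank $2$. Let $v_j$ and $t_j$ be the harmonic extensions of $u_j|_{\p D}$ and $T|_{\p D}$. By the maximum principle, $v_j$ is bounded and $v_j-t_j\to0$ uniformly. Testing the equation with $u_j-v_j$ gives $\|d(u_j-v_j)\|^2\le C\ep_j$.

Fix $\rho<1$, a cutoff $\chi\in C_c^\infty(\inte D)$ equal to $1$ near $\ov B_\rho$, and a linear left inverse $T'$ of $T$. For large $j$, the function $\chi_j=\chi\circ T'\circ u_j$ vanishes near $\p D$ and equals $1$ on $B_\rho$. Moreover $\|d\chi_j\|$ is bounded. Caccioppoli's inequality yields
\[
\|\chi_j\,d(v_j-t_j)\|\le2\|v_j-t_j\|_{L^\infty}\|d\chi_j\|\longrightarrow0 .
\]
Thus $d(u_j-t_j)\to0$ in $L^2$ on $B_\rho$. By the Rad\'o--Kneser--Choquet theorem \cite{Du}, the harmonic extension of a homeomorphism onto a convex plane curve is a diffeomorphism onto the region it bounds. So $t_j$ has area $\pi|Jf_\infty(x)|$, and
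\[
\pi\rho^2\vartheta(x)=\lim_jA_j(B_\rho)\le\pi|Jf_\infty(x)| .
\]
Now let $\rho\to1$.
\end{proof}

\begin{proof}[Proof of iii)]
Clearly $\spt\|V(f_\infty)\|\subset f_\infty(\Sigma)$. Let $y\in f_\infty(\Sigma)$ and let $r$ be small. For large $k$ the set $U_k=\bP_k^{-1}(B_r(y))$ has nonempty boundary and contains a point mapped into $B_{r/2}(y)$. By (\ref{rad}) and H\"older's inequality,
\[
r/2\le C\big(\nu_k(U_k)^{1/2}+\nu_k(U_k)^{1-1/p}\big).
\]
By ii) it follows that $\|V(f_\infty)\|(\ov B_r(y))>0$.
\end{proof}

\subsection{Extraction of the bubbles}

Let $\Sigma=\Sp^2$. A {\it frame} is a sequence $m_k\in{\mathcal M}^+(\Sp^2)$. Along a subsequence, two frames are either {\it equivalent}, meaning that $m_k^{-1}m_k'$ converges in ${\mathcal M}^+(\Sp^2)$, or {\it divergent}, meaning that it leaves every compact set.

In a given frame, $u_k=\bP_k\circ m_k$ is bounded in $W^{1,2}$ and $\Delta u_k$ is bounded in $L^1$. So $u_k\to\xi$ weakly in $W^{1,2}$, strongly in $W^{1,q}$ for $q<2$, and almost everywhere together with its gradient. The {\it bubble} $\xi$ is weakly conformal, and $\Delta\xi$ is a finite measure. Let $\nu_\xi$ be its area measure, and let $\nu$ and $\mu$ be the limits of $\nu_k$ and $\mu_k$ in this frame. The next lemma is in the spirit of Lions \cite{Li}.

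\begin{Lm}\label{lm-atom}
The bubble $\xi$ is continuous, and the measure $\nu-\nu_\xi\ge0$ is purely atomic.
\end{Lm}
\begin{proof}
Put $\omega(W)=\nu(W)^{1/2}+\mu(W)$. Each annulus $B_{2r}(x)\setminus B_r(x)$ contains a circle whose image under $u_k$ has length at most $C\nu_k(B_{2r}(x)\setminus B_r(x))^{1/2}$. Apply (\ref{rad}) to the discs and annuli bounded by such circles. For $0<r'<r$ we get
\[
\limsup_k\,\osc_{B_r(x)}u_k\le C\omega(\ov B_{2r}(x)),\qquad\limsup_k\,\osc_{B_r(x)\setminus B_{r'}(x)}u_k\le C\omega(\ov B_{2r}(x)\setminus\{x\}).
\]
The last bound tends to $0$ with $r$, so $\xi$ is continuous. The first bound gives $|u_k-\xi|\le C\omega(\ov B_{2r}(x))+o(1)$ on $B_r(x)$. Test the equation for $u_k$ with $\chi(u_k-\xi)$, where $\chi\ge0$ is supported in $B_r(x)$. In the limit we obtain
\[
\nu-\nu_\xi\le C\omega(\ov B_{2r}(x))\,\mu\quad\mbox{on }B_r(x).
\]
For each $\ep>0$ only finitely many points satisfy $C\omega(\{x\})\ge\ep$. Outside these points $\nu-\nu_\xi\le\ep\mu$, and the lemma follows.
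\end{proof}

\begin{proof}[Proof of iv)]
Fix $\ep>0$. We claim that there are finitely many pairwise divergent frames whose bubbles have total area at least $\lim\Area(\bP_k)-C\ep$.

We build a tree. Its nodes are sequences of domains $U_k$ with $\ell_{g_k}(\p U_k)\to0$, and its root is $U_k=\Sp^2$. For a given node put $a=\lim\mu_k(U_k)$. If $a\le\ep$, the node is a leaf, and Lemma \ref{lm-iso} gives $\limsup\nu_k(U_k)\le\ep a$.

Suppose $a>\ep$. By Hersch's lemma \cite{He}, every finite measure on $\Sp^2$ without atoms has a M\"obius image with barycenter $0$. Choose a frame $m_k$ in which $\mu_k|_{U_k}$ has barycenter $0$. The limit of these measures then has no atom of mass larger than $a/2$. If this is the $j$-th frame constructed, use Lemma \ref{lm-atom} to choose a finite set $Z$ with
\[
\nu(\Sp^2\setminus Z)\le\Area(\xi)+2^{-j}\ep .
\]
Take $r_k\to0$ so slowly that $\nu_k(B_{r_k}(x))\to\nu(\{x\})$ for all $x\in Z$. By the Courant--Lebesgue lemma we can also arrange that the circles $\p B_{r_k}(x)$ are in general position and that their images have length tending to $0$. The children of the node are the sequences $U_k\cap m_k(B_{r_k}(x))$, $x\in Z$. Each has limiting $\mu_k$-measure at most $a/2$. The rest of $U_k$ has limiting area at most $\Area(\xi)+2^{-j}\ep$.

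Since $a$ is halved at each generation, the tree is finite. The leaves are disjoint, so their total limiting area is at most $\ep\sup_k\mu_k(\Sp^2)$. This gives the area bound in the claim.

To see that the frames diverge, note that a round disc containing $U_k$ cannot shrink to a point in the frame of $U_k$. In the frame of an ancestor, $U_k$ does lie in a shrinking disc. Two nodes in different branches lie in round discs separated by an annulus whose modulus tends to infinity, so in any frame one of the two discs shrinks. This proves the claim.

Now take $\ep=1,\frac12,\frac13,\dots$ and a diagonal subsequence. Keep one frame $m_k^i$ from each equivalence class that has a nonconstant bubble $\xi^i$. Equivalent frames give the same area, so $\sum_i\Area(\xi^i)\ge\Area(f_\infty)$.

For $i\ne j$, the maps $(m_k^i)^{-1}m^j_k$ converge to a constant, locally uniformly outside one point. So, for finitely many indices $i$ and compact sets $K_i$ avoiding a certain finite set, the sets $m^i_k(K_i)$ are disjoint for large $k$. Fatou's lemma and ii) give $\sum_iV(\xi^i)\le V(f_\infty)$. Comparing total masses, we get equality. Finally $\xi^i(\Sp^2)\subset f_\infty(\Sp^2)$ by i), so the last assertion follows from iii).
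\end{proof}

\section{Optimality of the exponents.}\label{s-ex}

The following spheres lie in a small ball of $\R^3$, so they can be placed in a flat torus $M$.

\medskip
\noindent{\bf No compactness for $0<p<1$.} The tube of radius $\ep$ around a fixed smooth arc, closed by two caps, satisfies $\int(1+|\mathbb I|^p)=O(\ep^{1-p})$. Take arcs that converge in the Hausdorff distance to a continuum which is not locally connected, and very thin tubes around them. Then $\int(1+|\mathbb I_k|^p)\to0$. No subsequence converges uniformly after reparametrization, because a continuous image of $\Sp^2$ is locally connected.

\medskip
\noindent{\bf Necks for $p=1$.} For thin tubes around a segment of length $l$, the integral $\int(1+|\bH|)$ tends to $\pi l$. The image of $f_\infty$ is the segment, while $V(f_\infty)=0$. So iii) fails for $p=1$. Every parametrization of these tubes by $\Sp^2$ has Lipschitz constant at least $l/\pi$. Hence Theorem \ref{th-lip} is sharp up to the constant, also for surfaces of arbitrarily large Willmore energy.

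\medskip
\noindent{\bf Infinitely many bubbles for $p<2$.} Take a chain of $k$ round spheres of radii $2^{-j}r$, $1\le j\le k$, and join consecutive ones by necks of size $\ep_k$. Each neck contributes $O(\ep_k^{2-p})$ to $\int|\mathbb I|^p$, and $\sum_j2^{-j(2-p)}<\infty$. So $\int(1+|\mathbb I_k|^p)$ is bounded if $\ep_k\to0$ fast enough. Each sphere of the infinite chain is a separate bubble. The point where they accumulate lies in $f_\infty(\Sp^2)$ but on none of them, so the closure in iv) cannot be omitted.

\end{document}
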